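# All homotopy groups of spheres in homotopy type theory

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove in homotopy type theory, constructively and uniformly in $n$ and $k$, that the group $\pi_{k+1}(\mathbb S^{n+1})$ is given by Milnor's classical formula, as an explicit subquotient of a finitely generated free group. The main tool is a geometric realization of simplicial sets which needs no infinite tower of coherences. We obtain it by carrying out the Kan–Thurston construction on groupoids and then collapsing acyclic types, an operation whose coherences are automatic. We also show that every individual value of a homotopy group of a sphere is a theorem of homotopy type theory. This extends Brunerie's $\pi_4(\mathbb S^3)\simeq\mathbb Z/2\mathbb Z$ to, for instance, $\pi_5(\mathbb S^3)\simeq\mathbb Z/2\mathbb Z$, $\pi_6(\mathbb S^3)\simeq\mathbb Z/12\mathbb Z$ and $\pi_{n+3}(\mathbb S^n)\simeq\mathbb Z/24\mathbb Z$ for $n\ge5$.

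**Keywords:** homotopy type theory, homotopy groups of spheres, geometric realization, acyclic types, simplicial groups

## Introduction

This paper is devoted to the following theorem. For $n,q:\mathbb N$, let $F^n_q$ be the free group on the nondecreasing sequences $(a_0,\dots,a_q)$ whose set of values is $[n]:=\{0,\dots,n\}$. Let $d_i:F^n_q\to F^n_{q-1}$ be the homomorphism which deletes $a_i$ from a generator if the result is still a generator, and sends it to $1$ otherwise.

**Theorem 1.** *In homotopy type theory, for all $n\ge0$ and $k\ge1$ there is a group isomorphism*
$$\pi_{k+1}(\mathbb S^{n+1})\;\simeq\;\frac{\bigcap_{i=0}^{k}\operatorname{Ker}\big(d_i:F^n_k\to F^n_{k-1}\big)}{d_0\Big(\bigcap_{i=1}^{k+1}\operatorname{Ker}\big(d_i:F^n_{k+1}\to F^n_{k}\big)\Big)}.$$

Here $\mathbb S^{n+1}$ is the higher inductive sphere, and $n$ and $k$ are variables of the type theory. We use the theory of [UF13], without excluded middle, choice, resizing or Whitehead's principle. The right-hand side involves only finite words, and by theorems of Milnor and Moore ([Mil72], [May67]) it is also the classical formula for the topological sphere. So theorem 1 says that the synthetic homotopy groups of spheres are the usual ones. Our second result concerns their individual values.

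**Theorem 2.** *Fix numerals $n,k\ge1$, and write the $k$-th homotopy group of the topological $n$-sphere as a finite product $A$ of cyclic groups. Then homotopy type theory proves $\pi_k(\mathbb S^n)\simeq A$.*

The main theorem of Brunerie's thesis [Bru16] is the case $(n,k)=(3,4)$. Theorem 2 is a statement about provability. The derivations it provides may be very long.

**Earlier work.** Brunerie's computation was simplified and formalized by Ljungström and Mörtberg [LM23], and another proof appears in [JH26]. For the next group, Jack and Ljungström [JL25] showed that $\pi_5(\mathbb S^3)$ has order $1$ or $2$. The Serre spectral sequence and its multiplicative structure were constructed by van Doorn [Doo18] and Kryazhev [Kry26], who both mention further homotopy groups as a goal.

The strongest general result known to us is the theorem of Barton and Campion [BC22] that all the groups $\pi_k(\mathbb S^n)$ are finitely presented. In a type theory with canonicity and a model in spaces, evaluating their proof would give the analogue of theorem 2. Our proof of theorem 2 uses neither property, and it is closer in spirit to Brown's computability theorem [Bro57]. Evaluation cannot give theorem 1, which has free variables. To our knowledge no uniform comparison with the classical groups was known, even assuming the axiom of choice.

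**The coherence problem.** The classical proof of theorem 1 goes through the geometric realization of simplicial sets. In type theory, attaching the $n$-simplices directly requires coherences whose dimension grows with $n$. This is the difficulty met in the problem of defining semisimplicial types (see [Buc19], [Alt26]).

We avoid it in two steps. First we replace each simplex by an acyclic groupoid. Groupoids can be glued strictly, and for a suitable choice the strict gluings are homotopy pushouts. Then we collapse these acyclic pieces. For a map out of an acyclic type, being constant is a mere proposition, so the collapses need no compatibility data.

The first step is the construction of Kan and Thurston [KT76]. We adapt Maunder's version [Mau81], including an embedding trick which goes back to Baumslag, Dyer and Heller [BDH80]. It works constructively thanks to the results of Wärn [Wär24] on pushouts and of Buchholtz, de Jong and Rijke [BJR24] on acyclic types.

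**Content of the paper.** Section 1 collects what we need about groupoids and acyclic types. In sections 2 and 3 we carry out the two steps above. In section 4 we compute the fibers of realized maps. In section 5 we apply this to simplicial groups and prove theorem 1. In section 6 we transfer classical results to type theory and prove theorem 2.

## 1 Groupoids and acyclic types

Sections 1 to 5 take place inside type theory. We use freely the flattening lemma, the long exact sequence of a fibration and the basic properties of truncations and connected maps ([UF13], [Bru16, chapters 1 and 2]).

A map is *faithful* if its fibers are sets. For a map of $1$-types this means that it is injective on identity types. A type is *acyclic* if its suspension is contractible. We rely on three results from the literature.

**Proposition 1.1** ([Wär24, theorems 5.3 and 5.4]). *The pushout of a span of faithful maps of $1$-types is a $1$-type, and the two maps into it are faithful.*

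**Proposition 1.2** ([BJR24, corollary 2.10 and section 7]). *For a type $A$, the following are equivalent:*

- *$A$ is acyclic;*
- *for every type $Y$, the constants map $Y\to(A\to Y)$ is an embedding;*
- *for every identity type $P=(y=_Yy')$, the constants map $P\to(A\to P)$ is an equivalence.*

*Moreover, there is a pointed connected acyclic $1$-type $\mathbb H$ with a faithful pointed map $\mathbb S^1\to\mathbb H$.*

The type $\mathbb H$ is the classifying type of Higman's group, and the map is one of its generators.

**Proposition 1.3** ([SDR20]). *The identity types of a sequential colimit are the sequential colimits of the identity types of its terms.*

The following definition fixes the amount of coherence that we use.

**Definition 1.4.** Let $\mathcal C$ be a category whose morphisms form sets. A *$2$-coherent functor* $\Phi$ from $\mathcal C$ to types consists of types $\Phi(X)$, maps $\Phi(f)$, homotopies $\Phi(\mathrm{id})\sim\mathrm{id}$ and $\Phi(g\circ f)\sim\Phi(g)\circ\Phi(f)$, and $2$-dimensional homotopies witnessing the unit and associativity laws for these. A *natural transformation* consists of maps and naturality homotopies, compatible with the homotopies for identities and composites.

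Such a functor sends commutative squares to filled squares. It also sends commutative prisms and cubes to filled ones, as one sees by cutting them into tetrahedra and using associativity. It therefore acts on maps between pushout squares, and on maps between sequences equipped with cocones.

### Groupoids

By a *groupoid* we mean a strict one, with a set of objects and sets of arrows. A group is a groupoid with one object. Groupoids form an ordinary category, whose colimits are given by generators and relations.

The Rezk completion [UF13, section 9.9] associates to a groupoid $\mathcal G$ a $1$-type $\mathbf B\mathcal G$ and a surjection $[-]:\operatorname{Ob}\mathcal G\to\mathbf B\mathcal G$ with $\mathcal G(x,y)\simeq([x]=[y])$. Maps from $\mathbf B\mathcal G$ to a $1$-type $Y$ are the same as functors from $\mathcal G$ to the points and paths of $Y$. A functor $f$ is faithful if and only if $\mathbf Bf$ is.

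**Definition 1.5.** An *amalgam* is a pushout of groupoids $\mathcal A\sqcup^{\mathcal C}\mathcal B$ in which both functors out of $\mathcal C$ are faithful and at least one is bijective on objects.

**Proposition 1.6.**

1. *$\mathbf B$ is a $2$-coherent functor, and it preserves set-indexed sums and sequential colimits.*
2. *If $\mathcal C\to\mathcal B$ is bijective on objects, then $\mathbf B(\mathcal A\sqcup^{\mathcal C}\mathcal B)\simeq\|\mathbf B\mathcal A\sqcup^{\mathbf B\mathcal C}\mathbf B\mathcal B\|_1$.*
3. *$\mathbf B$ sends an amalgam to a pushout of types, and the functors from $\mathcal A$ and $\mathcal B$ to the amalgam are faithful.*

*Proof.* (1) We define $\mathbf Bf$ by $[x]\mapsto[f(x)]$, and take the structural homotopies to be constant paths at the points $[x]$. Two homotopies between maps from $\mathbf B\mathcal G$ to a $1$-type are equal as soon as they agree at these points, which gives the laws. Sums and sequential colimits of groupoids are computed on the sets of objects and of arrows. Hence the comparison maps are surjective and are equivalences on identity types, by proposition 1.3 in the case of sequences.

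(2) We identify the objects of $\mathcal B$ with those of $\mathcal C$. The pushout has the objects of $\mathcal A$. It is generated by the arrows of $\mathcal A$ and $\mathcal B$, subject to their composition laws and to the identification of the two images of each arrow of $\mathcal C$. So a functor from it to a $1$-type $Y$ is a functor $u:\mathcal A\to Y$ together with an extension of $u|_{\mathcal C}$ to $\mathcal B$ having the same action on objects.

On the other hand, a cocone of types consists of functors $u:\mathcal A\to Y$ and $v:\mathcal B\to Y$ and a natural family of paths $h_c:u(c)=v(c)$. The pair formed by $h$ and the object part of $v$ ranges over a contractible type. Contracting it gives the previous description.

(3) By proposition 1.1 the pushout of types is already a $1$-type and the maps into it are faithful. We conclude by (2). ∎

### Embedding a double

We call $f:X\to X'$ a *quasi-equivalence* if $(X'\to P)\to(X\to P)$ is an equivalence for every identity type $P$ of every type. Quasi-equivalences satisfy two-out-of-three. They are stable under pushout and under product with a fixed type, by the universal properties. By proposition 1.2, a type $A$ is acyclic exactly when $A\to\mathbf 1$ is a quasi-equivalence.

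**Proposition 1.7.** *Given a map $i:X\to Y$, let $\widehat Y:=Y\sqcup^X(X\times\mathbb H)$, where $X\to X\times\mathbb H$ is given by the basepoint. The map $Y\to\widehat Y$ is a quasi-equivalence, and it extends from the first copy of $Y$ to a map*
$$e:Y\sqcup^XY\to\widehat Y.$$
*If $i$ is a faithful map of $1$-types, then $\widehat Y$ is a $1$-type and $e$ is faithful.*

*Proof.* The map $\mathbf 1\to\mathbb H$ is a quasi-equivalence, hence so are $X\to X\times\mathbb H$ and its pushout $Y\to\widehat Y$.

Let $Y':=Y\sqcup^X(X\times\mathbb S^1)$, so that $\widehat Y\simeq Y'\sqcup^{X\times\mathbb S^1}(X\times\mathbb H)$. Consider the map $Y'\to\mathbb S^1$ which is constant on $Y$ and is the projection on $X\times\mathbb S^1$. Let $C$ be its fiber over the basepoint. By the flattening lemma and $\Omega\mathbb S^1\simeq\mathbb Z$, the type $C$ is the pushout of
$$Y\times\mathbb Z\longleftarrow X\times\mathbb Z\longrightarrow X.$$
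Replacing $\mathbb Z$ by its retract $\{0,1\}$ gives $Y\sqcup^XY$, which is therefore a retract of $C$. We define $e$ as the composite
$$Y\sqcup^XY\longrightarrow C\longrightarrow Y'\longrightarrow\widehat Y.$$

Assume now that $i$ is a faithful map of $1$-types. By proposition 1.1, $Y'$ is a $1$-type and $X\times\mathbb S^1\to Y'$ is faithful. A second application shows that $\widehat Y$ is a $1$-type and that $Y'\to\widehat Y$ is faithful. The fibers of $C\to Y'$ are identity types of $\mathbb S^1$, so this map is faithful and $C$ is a $1$-type. Finally the first map has a retraction, so it is injective on identity types. ∎

## 2 The Kan–Thurston construction

A *semisimplicial set* $K$ is a family of sets $K_n$ with face maps satisfying the usual identities. We write $D^n$ for the semisimplicial $n$-simplex and $\partial D^n$ for its boundary. An *inclusion*, of semisimplicial or simplicial sets, is a map which is injective with decidable image in each degree.

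We call $K$ *regular* if each $K_n$ has decidable equality and the vertices of each simplex are pairwise distinct. In that case every simplex $\sigma:D^n\to K$ is an inclusion.

The *admissible colimits* are the sums indexed by a set with decidable equality, the pushouts along an inclusion, and the colimits of sequences of inclusions. The result of this section is the following.

**Proposition 2.1.** *There is a colimit-preserving functor $T$ from semisimplicial sets to groupoids, with $\operatorname{Ob}T(K)=K_0$, such that*

1. *each type $\mathbf BT(D^n)$ is acyclic;*
2. *$\mathbf BT$ sends an admissible colimit, all of whose terms and whose value are regular, to a colimit of types.*

### Definition of $T$

We define by induction on $n$ two functors $T_n$ and $U_n$ from semisimplicial sets to groupoids, and a natural transformation $\theta_n:T_n\to U_n$. The objects of $T_n(K)$ are the vertices of $K$, and $U_n(K)$ is a group. All of these depend only on the simplices of dimension at most $n$. The role of $U_n(K)$ is to be an acyclic group containing $T_n(K)$.

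For $n=0$, we let $T_0(K)$ be the discrete groupoid on $K_0$ and $U_0(K)$ the trivial group. For $n\ge1$ we first define five groupoids.

- Let $X_n:=T_{n-1}(D^n)$ and $W_n:=U_{n-1}(D^n)$. We have $\theta_{n-1}:X_n\to W_n$.
- Let $A_n$ have objects $[n]$, with every set of arrows equal to $W_n$ and composition as in $W_n$. Then $\theta_{n-1}$ factors as $X_n\to A_n\to W_n$. The first functor is the identity on objects, and the second induces an equivalence $\mathbf BA_n\simeq\mathbf BW_n$.
- Let $M_n$ be the group $W_n\sqcup^{X_n}A_n$. By proposition 1.6, $\mathbf BM_n\simeq\|\mathbf BW_n\sqcup^{\mathbf BX_n}\mathbf BW_n\|_1$.
- Let $V_n:=\pi_1(\widehat{\mathbf BW_n})$, where proposition 1.7 is applied to $\mathbf BX_n\to\mathbf BW_n$. The map $e$ induces a homomorphism $M_n\to V_n$, and hence functors from $W_n$ and $A_n$ to $V_n$ which agree on $X_n$.

We then set
$$T_n(K):=T_{n-1}(K)\sqcup^{K_n\times X_n}(K_n\times A_n),\qquad U_n(K):=U_{n-1}(K)\sqcup^{K_n\times W_n}(K_n\times V_n).\tag{$*$}$$
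On the summand indexed by $\sigma:D^n\to K$, the attaching functors are $T_{n-1}(\sigma)$ and $U_{n-1}(\sigma)$. The transformation $\theta_n$ is induced by $\theta_{n-1}$ and by $A_n\to V_n$. Finally we define $T(K):=\operatorname{colim}_nT_n(K)$.

The recursion raises no coherence problem, since every equation in it is an equation in a set of functors.

### Faithfulness and acyclicity

**Proposition 2.2.** *For every $n$, every regular $K$ and every inclusion $L\subset K$:*

1. *the functors $T_n(L)\to T_n(K)$ and $U_n(L)\to U_n(K)$ are faithful;*
2. *the functor $\theta_n:T_n(K)\to U_n(K)$ is faithful;*
3. *the type $\mathbf BU_n(K)$ is acyclic.*

*Proof.* The case $n=0$ is immediate. Let $n\ge1$ and assume the result for $n-1$.

By (2), the functors $X_n\to W_n$ and $X_n\to A_n$ are faithful, so $M_n$ is an amalgam. Hence $W_n\to M_n$ is faithful and $\mathbf BM_n\simeq\mathbf BW_n\sqcup^{\mathbf BX_n}\mathbf BW_n$. The type $\widehat{\mathbf BW_n}$ is connected, and it is a $1$-type by proposition 1.7, so it is equivalent to $\mathbf BV_n$. The same proposition now says that $M_n\to V_n$ is faithful and that $\mathbf BW_n\to\mathbf BV_n$ is a quasi-equivalence. By (1) applied to the inclusions $\sigma:D^n\to K$, the attaching functors are faithful. Therefore both pushouts $(*)$ are amalgams, for $K$ and for $L$.

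(3) The map $\mathbf BU_{n-1}(K)\to\mathbf BU_n(K)$ is a pushout of $K_n\times\mathbf BW_n\to K_n\times\mathbf BV_n$. It is thus a quasi-equivalence with acyclic domain, and so its codomain is acyclic.

(1) Let $S:=K_n\setminus L_n$ and
$$\mathcal P:=T_{n-1}(K)\sqcup^{T_{n-1}(L)}T_n(L).$$
This is an amalgam, so $T_n(L)\to\mathcal P$ and $T_{n-1}(K)\to\mathcal P$ are faithful. It follows that $T_n(K)\cong\mathcal P\sqcup^{S\times X_n}(S\times A_n)$ is an amalgam too, so $\mathcal P\to T_n(K)$ is faithful. The argument for $U_n$ is the same, with $W_n\to V_n$ in place of $X_n\to A_n$.

(2) Let $\mathcal Q:=U_{n-1}(K)\sqcup^{K_n\times X_n}(K_n\times A_n)$. Pasting of pushouts gives
$$\mathcal Q\cong U_{n-1}(K)\sqcup^{T_{n-1}(K)}T_n(K),\qquad\mathcal Q\cong U_{n-1}(K)\sqcup^{K_n\times W_n}(K_n\times M_n),$$
$$U_n(K)\cong\mathcal Q\sqcup^{K_n\times M_n}(K_n\times V_n).$$
The first is an amalgam, so $T_n(K)\to\mathcal Q$ is faithful. The second is an amalgam, so $K_n\times M_n\to\mathcal Q$ is faithful. Hence the third is an amalgam and $\mathcal Q\to U_n(K)$ is faithful. The composite $T_n(K)\to\mathcal Q\to U_n(K)$ is $\theta_n$. ∎

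*Proof of proposition 2.1.* The functor $T_0$ preserves colimits, and so does $K\mapsto K_n\times\mathcal G$ for any groupoid $\mathcal G$. Since colimits commute with colimits, so do all the $T_n$ and $T$. By proposition 2.2, $T$ sends inclusions of regular semisimplicial sets to faithful functors.

The groupoid $T(D^0)$ is a point. For $n\ge1$ we have $T(\partial D^n)\cong X_n$ and $T(D^n)\cong A_n$, and $\mathbf BA_n\simeq\mathbf BW_n$ is acyclic. This proves (1).

For (2), sums and sequences are covered by proposition 1.6. Let $K'=L'\sqcup^LK$, where $L\subset K$ is an inclusion. Let $K^n$ be the union of $L$ and the $n$-skeleton of $K$, with $K^{-1}=L$, and define $K'^n$ in the same way from $L'\subset K'$. With $S:=K_n\setminus L_n$ we have a diagram
$$\begin{array}{ccccc}S\times\partial D^n&\to&K^{n-1}&\to&K'^{n-1}\\ \downarrow&&\downarrow&&\downarrow\\ S\times D^n&\to&K^n&\to&K'^n\end{array}$$
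in which the left square and the outer rectangle are pushouts. If $n\ge1$, then $T$ sends both to amalgams, because $K$ and $K'$ are regular. If $n=0$, it sends both to sums with the discrete groupoid $S$. In either case $\mathbf BT$ sends them to pushouts of types, and hence does the same for the right square.

By pasting, $\mathbf BT(K'^n)$ is the pushout of $\mathbf BT(L')\leftarrow\mathbf BT(L)\to\mathbf BT(K^n)$ for every $n$. We conclude by taking the colimit over $n$. Any compatibility beyond $2$-coherence is automatic here, because $\mathbf BT$ takes values in $1$-types. ∎

## 3 Geometric realization

### Collapsing the acyclic simplices

**Definition 3.1.** For a semisimplicial set $K$, let $R(K)$ be the pushout of
$$\mathbf BT(K)\longleftarrow\sum_{m:\mathbb N}K_m\times\mathbf BT(D^m)\longrightarrow\sum_{m:\mathbb N}K_m,$$
where the left map is $\mathbf BT(\sigma)$ on the summand of $\sigma$. We write $q_K:\mathbf BT(K)\to R(K)$ for the canonical map. It is surjective, being a pushout of a surjection.

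A map $u:\mathbf BT(K)\to Y$ is *collapsing* if, for every simplex $\sigma$, the map $u\circ\mathbf BT(\sigma)$ is equal to a constant map.

**Proposition 3.2.**

1. *For every type $Y$, composition with $q_K$ is an embedding $(R(K)\to Y)\to(\mathbf BT(K)\to Y)$, whose image consists of the collapsing maps.*
2. *$R$ is a $2$-coherent functor and $q$ is a natural transformation.*
3. *$R$ preserves the colimits of proposition 2.1(2).*
4. *Each $R(D^m)$ is contractible.*

*Proof.* (1) By the universal property of the pushout, the fiber over $u$ is
$$\prod_{m:\mathbb N}\ \prod_{\sigma:K_m}\ \sum_{y:Y}\big(u\circ\mathbf BT(\sigma)=\mathrm{const}_y\big).$$
Since $\mathbf BT(D^m)$ is acyclic, this is a mere proposition by proposition 1.2.

(2) For $f:K\to L$, the map $q_L\circ\mathbf BT(f)$ is collapsing. This gives $R(f)$ and a homotopy $R(f)\circ q_K\sim q_L\circ\mathbf BT(f)$. An embedding induces equivalences on all iterated identity types. So homotopies between maps out of $R(K)$, and homotopies between those, correspond exactly to their restrictions along $q_K$. There are therefore unique homotopies $R(\mathrm{id})\sim\mathrm{id}$ and $R(g\circ f)\sim R(g)\circ R(f)$ making $q$ natural. After restriction along $q_K$, their unit and associativity laws follow from those of $\mathbf BT$.

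(3) Let $K$ be such a colimit of the $K^i$. By (1) and (2), cocones from $(R(K^i))$ to $Y$ are the same as cocones from $(\mathbf BT(K^i))$ to $Y$ whose components are collapsing. By proposition 2.1, these are the maps $\mathbf BT(K)\to Y$ which are collapsing on each $K^i$. Every simplex of $K$ merely comes from some $K^i$, so these are exactly the collapsing maps, that is, the maps $R(K)\to Y$.

(4) A map out of $\mathbf BT(D^m)$ is collapsing if and only if it is constant. Hence $Y\to(R(D^m)\to Y)$ is an equivalence for every $Y$. ∎

### Simplicial sets

From now on, all simplicial sets and simplicial groups in type theory are assumed to have decidable equality in each degree. This property is stable under finite limits and admissible colimits.

Being degenerate is then decidable, and the Eilenberg–Zilber lemma holds with its usual proof (see [GSS22]). So $K$ is the union of its skeleta, and
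$$\mathrm{sk}_nK\cong\mathrm{sk}_{n-1}K\sqcup^{S\times\partial\Delta^n}(S\times\Delta^n),\tag{$**$}$$
where $S$ is the set of nondegenerate $n$-simplices. A property therefore holds for all simplicial sets if it holds for the $\Delta^n$ and is stable under sums, the pushouts $(**)$ and increasing unions. Indeed, it follows for simplicial sets of dimension at most $n$ by induction on $n$, since $\partial\Delta^n$ has dimension less than $n$. We call this *cell induction*. It applies equally to simplicial sets over a fixed base.

To make a simplicial set regular we use a device of Segal [Seg68].

**Definition 3.3.** For a simplicial set $K$, let $K^\sharp$ be the regular semisimplicial set
$$K^\sharp_m:=K_m\times\{(i_0<\dots<i_m)\text{ in }\mathbb N\},$$
with faces taken in both factors. The *geometric realization* of $K$ is $|K|:=R(K^\sharp)$.

We write $S^n_\bullet:=\Delta^0\sqcup^{\partial\Delta^n}\Delta^n$ for the simplicial sphere.

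**Proposition 3.4.**

1. *Realization is a $2$-coherent functor which preserves admissible colimits.*
2. *The realizations of $\Delta^m$, of $\Delta^m\times\Delta^l$ and of the horns are contractible.*
3. *Each vertex of $K$ determines a point of $|K|$, and $K_0\to|K|$ is surjective.*
4. *We have $|\partial\Delta^{n+1}|\simeq\mathbb S^n\simeq|S^n_\bullet|$ for every $n:\mathbb N$.*

*Proof.* (1) The functor $K\mapsto K^\sharp$ preserves colimits and inclusions, so this follows from proposition 3.2.

(2) Call a finite ordered simplicial complex a *cone* if it has a vertex lying in every maximal simplex. We first show that $R(C)$ is contractible for every cone $C$, by induction on the number of simplices. If $C$ has one maximal simplex, this is proposition 3.2(4). Otherwise let $C'$ be generated by one maximal simplex and $C''$ by the others. Then $C'$, $C''$ and $C'\cap C''$ are smaller cones, and $R(C)$ is a pushout of contractible types.

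Now let $K$ be $\Delta^m$ or $\Delta^m\times\Delta^l$. It is the nerve of a finite poset with a greatest element $t$. A simplex of $K^\sharp$ is a sequence of pairs $(a_0,i_0),\dots,(a_r,i_r)$ with $a_0\le\dots\le a_r$ and $i_0<\dots<i_r$. Let $C_j$ consist of the simplices whose vertices lie in $\{(a,i)\mid i<j\}\cup\{(t,j)\}$. It is a cone with apex $(t,j)$, and $K^\sharp$ is the increasing union of the $C_j$. Hence $|K|$ is contractible.

The induction on cones can now be repeated with $|-|$ in place of $R$. This covers the horns.

(3) A vertex $v:\Delta^0\to K$ gives a map from the contractible type $|\Delta^0|$ to $|K|$. Every point of $|K|$ is merely of the form $q[(v,i)]$, and such a point lies in the image of this map.

(4) The simplicial set $\partial\Delta^{n+1}$ is the union of a horn and a face along $\partial\Delta^n$. By (1) and (2), both $|\partial\Delta^{n+1}|$ and $|S^n_\bullet|$ are the suspension of $|\partial\Delta^n|$. We conclude by induction, since $|\partial\Delta^0|$ is empty. ∎

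Let $\Pi K$ be the *edge-path groupoid* of $K$. Its objects are the vertices. It has a generator $x:d_1x\to d_0x$ for each edge $x$, and a relation $d_2z\cdot d_0z=d_1z$ for each $2$-simplex $z$, where composition is written in diagrammatic order. The functor $\Pi$ preserves colimits, and $\Pi\Delta^m$ has exactly one arrow between any two objects.

**Proposition 3.5.** *There is an equivalence $\|\,|K|\,\|_1\simeq\mathbf B\Pi K$ compatible with vertices. In particular $\pi_1(|K|,v)\simeq\Pi K(v,v)$.*

*Proof.* There is a unique functor $T(D^m)\to\Pi\Delta^m$ which is the identity on objects, and these functors commute with faces. Since $K^\sharp$ is the colimit of its simplices and $T$ preserves colimits, they give a natural functor $T(K^\sharp)\to\Pi K$. The induced map of types is collapsing, because $\mathbf B\Pi\Delta^m$ is contractible. By proposition 3.2(1) we get a natural transformation $|K|\to\mathbf B\Pi K$.

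We show by cell induction that it is an equivalence after $1$-truncation. For $\Delta^m$ both sides are contractible. Both sides preserve sums and increasing unions. Both send $(**)$ to a pushout up to $1$-truncation: for $n=0$ it is a sum, and for $n\ge1$ proposition 1.6(2) applies, as $\partial\Delta^n\to\Delta^n$ is bijective on vertices. ∎

## 4 Fibers of simplicial maps

In this section $\tau$ denotes either the identity on types or the truncation $\|-\|_\ell$ for some $\ell\ge0$. A map $f$ is a *$\tau$-equivalence* if $\tau f$ is an equivalence. In the second case we also say *$\ell$-equivalence*. The next two propositions adapt a classical argument by fiberwise localization (see [Far96]).

**Proposition 4.1.** *Let $(p_i:E_i\to B_i)$ be a map between two spans, two sequences or two set-indexed families of types, and let $p:E\to B$ be its colimit. Assume that each arrow $i\to j$ of the diagram induces $\tau$-equivalences from the fibers of $p_i$ to the corresponding fibers of $p_j$. Then the maps from the fibers of each $p_i$ to the corresponding fibers of $p$ are $\tau$-equivalences.*

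*Proof.* Write $E_i=\sum_{b:B_i}P_i(b)$. By univalence the families $\tau P_i$ glue to a family $Q$ over $B$. By the flattening lemma, $\sum_bQ(b)$ is the colimit of the types $\sum_b\tau P_i(b)$. We obtain a map $g:E\to\sum_bQ(b)$ over $B$.

If $\tau$ is the identity, then $g$ is an equivalence. Otherwise $g$ is a colimit of $\ell$-connected maps. Such maps are characterized by inducing equivalences on sections of families of $\ell$-types [UF13, lemma 7.5.7], and sections over a colimit form the limit of the sections over its terms. So $g$ is $\ell$-connected, and hence is $\ell$-connected on each fiber over $B$.

For $b:B_i$ we now have maps $P_i(b)\to\mathrm{fib}_p(b)\to\tau P_i(b)$. The second map and the composite are $\tau$-equivalences, so the first is one too. ∎

For a map $p:E\to B$ of simplicial sets and a map $f:C\to B$, we write $E_f$ for the pullback $C\times_BE$.

**Proposition 4.2.** *Assume that for every simplex $\sigma:\Delta^m\to B$ and every vertex $v:\Delta^0\to\Delta^m$, the map $|E_{\sigma v}|\to|E_\sigma|$ is a $\tau$-equivalence. Then for every vertex $b$ of $B$, the map*
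$$|E_b|\to\mathrm{fib}_{|p|}(b)$$
*is a $\tau$-equivalence. If $B$ has dimension at most $d$, the assumption is only needed for $m\le d$.*

*Proof.* Call $f:C\to B$ *good* if the conclusion holds for $E_f\to C$ at every vertex of $C$. Simplices are good by assumption, since $|\Delta^m|$ is contractible.

A map between good objects over $B$ induces $\tau$-equivalences on the fibers over vertices, by two-out-of-three. It then does so on all fibers, by proposition 3.4(3). Pullback along $p$ preserves colimits and inclusions, so proposition 4.1 applies to the realization of any admissible colimit of good objects. Each vertex of the colimit comes from one of the terms, so the colimit is good.

By cell induction, $\mathrm{id}_B$ is good. If $B$ has dimension at most $d$, the induction only uses simplices of dimension at most $d$. ∎

**Corollary 4.3.** *The map $|K\times L|\to|K|\times|L|$ is an equivalence. Simplicially homotopic maps have homotopic realizations.*

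*Proof.* The projection $|\Delta^m\times L|\to|L|$ is an equivalence by cell induction on $L$, the case $L=\Delta^l$ being proposition 3.4(2). So each vertex of $\Delta^m$ induces an equivalence $|L|\to|\Delta^m\times L|$. Proposition 4.2, applied to $K\times L\to K$, shows that $|K\times L|\to|K|\times|L|$ is an equivalence on the fiber over each vertex of $K$, hence on all fibers. The second claim follows because $|\Delta^1|$ is contractible. ∎

## 5 Simplicial groups

### Moore's formula

For a simplicial group $G$ and $k\ge1$, we define subgroups of $G_k$ by
$$N_k(G):=\bigcap_{i=1}^k\operatorname{Ker}d_i,\qquad Z_k(G):=\bigcap_{i=0}^k\operatorname{Ker}d_i.$$
The group $d_0N_{k+1}(G)$ is contained in $Z_k(G)$ because $d_id_0=d_0d_{i+1}$. It is normal in $G_k$ because $d_0s_0=\mathrm{id}$. We set
$$h_k(G):=Z_k(G)/d_0N_{k+1}(G),$$
and we point $|G|$ by the vertex $1$.

**Proposition 5.1.** *For every $k\ge1$ there is a group isomorphism $\pi_k|G|\simeq h_k(G)$.*

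We first treat $k=1$, and then reduce to that case.

**Proposition 5.2.** *We have $\pi_1|G|\simeq h_1(G)$.*

*Proof.* Let $I:=d_0N_2(G)$. For edges $x:a\to b$ and $y:b\to c$, put $x*y:=x\,(s_0b)^{-1}y$. This makes $G_1/I$ the set of arrows of a groupoid $\mathcal E$ with objects $G_0$, identities $s_0a$ and inverses $(s_0b)x^{-1}(s_0a)$. We have $\mathcal E(1,1)=h_1(G)$ as groups. By proposition 3.5 it is enough to show that $\Pi G\cong\mathcal E$.

The $2$-simplex $w:=(s_1x)(s_0s_0b)^{-1}(s_0y)$ satisfies $d_2w=x$, $d_0w=y$ and $d_1w=x*y$. The $2$-simplices with the same $d_2$ and $d_0$ are the $zw$ with $z$ in $\operatorname{Ker}d_0\cap\operatorname{Ker}d_2$.

The image of this subgroup under $d_1$ is $I$. Indeed, if $z$ lies in it, then $z^{-1}(s_0d_1z)$ lies in $N_2(G)$ and has $d_0$ equal to $d_1z$. Conversely, if $z'$ lies in $N_2(G)$, then $(s_0d_0z')z'^{-1}$ lies in the subgroup and has $d_1$ equal to $d_0z'$.

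So the relations of $\Pi G$ say exactly that the composite of $x$ and $y$ equals every edge in the coset $I(x*y)$. These relations hold in $\mathcal E$. Taking $y=s_0b$ shows that edges in the same coset are equal in $\Pi G$. The identity on edges therefore induces mutually inverse functors between $\Pi G$ and $\mathcal E$. ∎

Let $(PG)_m$ be the group of those $x:G_{m+1}$ whose last vertex is $1$. With the operators $d_0,\dots,d_m$ and $s_0,\dots,s_m$, this is a simplicial group. The last face $d_{m+1}$ defines a homomorphism $p:PG\to G$, and we write $\Omega G$ for its kernel.

**Proposition 5.3.** *For every $k\ge1$ we have $\pi_{k+1}|G|\simeq\pi_k|\Omega G|$.*

*Proof.* For $\alpha:[m]\to[1]$, define $\rho_\alpha:[m+1]\to[m+1]$ by $\rho_\alpha(i)=i$ if $i\le m$ and $\alpha(i)=0$, and $\rho_\alpha(i)=m+1$ otherwise. Then $(x,\alpha)\mapsto\rho_\alpha^*x$ is a simplicial homotopy $PG\times\Delta^1\to PG$ from the identity to the constant map. So $|PG|$ is contractible.

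We now check the assumption of proposition 4.2 for $E=PG$, with $\tau$ the identity. Let $\sigma:G_m$. To show that every fiber of $|E_{\sigma v}|\to|E_\sigma|$ is contractible, we may assume given a point of $|E_\sigma|$. As the goal is a mere proposition, we may then assume given a vertex of $E_\sigma$. Thus some vertex $a$ of $\sigma$ lies in the subgroup $p((PG)_0)$ of $G_0$.

Let $g$ be the last vertex of $\sigma$, and $x$ the edge of $\sigma$ from $a$ to $g$. The edge $x(s_0g)^{-1}$ shows that $ag^{-1}$ lies in this subgroup, hence so does $g$. Choose an edge $e$ from $g$ to $1$, and put
$$y:=(s_m\sigma)\,(s_0^{m+1}g)^{-1}\,(s_0^me).$$
Its last vertex is $1$ and $d_{m+1}y=\sigma$, so $y$ is a lift of $\sigma$ to $PG$. Multiplication by $y$ gives an isomorphism $\Delta^m\times\Omega G\cong E_\sigma$ over $\Delta^m$. By corollary 4.3, the map $|E_{\sigma v}|\to|E_\sigma|$ is an equivalence.

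Hence $|\Omega G|$ is the fiber of $|PG|\to|G|$, and the long exact sequence gives the result. ∎

*Proof of proposition 5.1.* For $k\ge1$, the definitions give $Z_k(\Omega G)=Z_{k+1}(G)$ and $N_{k+1}(\Omega G)=N_{k+2}(G)$. Hence $h_k(\Omega G)=h_{k+1}(G)$. The result follows from propositions 5.2 and 5.3 by induction on $k$, for all $G$ at once. ∎

### Milnor's construction

For a pointed simplicial set $K$, let $(FK)_m$ be the group generated by $K_m$ with the single relation $\star=1$. Its elements are the reduced words on $K_m\setminus\{\star\}$, so it has decidable equality. These groups form a simplicial group $FK$.

**Proposition 5.4.** *There is a pointed equivalence $\Omega\Sigma|K|\simeq|FK|$.*

*Proof.* As in the treatment of the James construction in [Bru16, chapter 3], we build a fibration over the suspension with contractible total space.

Write $G:=FK$. The map $(x,g)\mapsto gx$ and corollary 4.3 give $\mu:|K|\times|G|\to|G|$. Since $(x,g)\mapsto(x,gx)$ is an automorphism of $K\times G$, each $\mu(x,-)$ is an equivalence. We can therefore define a family over $\Sigma|K|$ with fiber $|G|$ over both poles and with transport $\mu(x,-)$ along the meridian of $x$. By the flattening lemma, its total space is the pushout of the realization of the span
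$$G\xleftarrow{\ (x,g)\mapsto g\ }K\times G\xrightarrow{\ (x,g)\mapsto gx\ }G.$$
It is enough to prove that this pushout is contractible. Transport of the point $1$ is then the required pointed equivalence.

In degree $m$ we view the span as a bipartite graph, with left and right vertices $G_m$ and edges $K_m\times G_m$. An *alternating word* of length $r$ is an expression $x_1x_2^{-1}x_3\cdots x_r^{\pm1}$ with $x_i:K_m$ and $x_i\ne x_{i+1}$. Deleting the letters $\star$ from an alternating word gives a reduced word. Conversely, given a reduced word and a parity, there is exactly one way of inserting letters $\star$ to get an alternating word of that parity. We represent left vertices by words of even length and right vertices by words of odd length, and call this length the *depth*.

Each edge joins an alternating word to an extension of it by one letter. We define the depth of an edge as that of its deeper end. For $r\ge1$, taking the deeper end is a bijection from the edges of depth $r$ to the vertices of depth $r$.

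A simplicial operator acts on a word letter by letter, after which equal neighbors cancel, so it does not increase depth. The elements of depth at most $r$ thus form a span of decidable simplicial subsets
$$G^{\mathrm{left}}(r)\longleftarrow E(r)\longrightarrow G^{\mathrm{right}}(r).$$
Let $Y_r$ be the pushout of its realization. For $r=0$ the span is $\Delta^0\leftarrow\emptyset\to\emptyset$, so $Y_0$ is contractible.

For odd $r$ we have $G^{\mathrm{left}}(r)=G^{\mathrm{left}}(r-1)$, and the bijection above says that
$$G^{\mathrm{right}}(r)\cong G^{\mathrm{right}}(r-1)\sqcup^{E(r-1)}E(r).$$
Realization preserves this pushout, so $Y_{r-1}\to Y_r$ is an equivalence by pasting. For even $r>0$ the same holds with left and right exchanged. Finally, realization preserves increasing unions and pushouts commute with sequential colimits. The total space is therefore $\operatorname{colim}_rY_r$, which is contractible. ∎

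*Proof of theorem 1.* The $q$-simplices of $S^n_\bullet$ other than the basepoint are the nondecreasing surjections $[q]\to[n]$. So $F(S^n_\bullet)$ has the groups $F^n_q$ and the faces $d_i$ of the introduction. Propositions 3.4(4), 5.4 and 5.1 give
$$\pi_{k+1}(\mathbb S^{n+1})\simeq\pi_k(\Omega\Sigma|S^n_\bullet|)\simeq\pi_k|F(S^n_\bullet)|\simeq h_k(F(S^n_\bullet)).\qquad∎$$

## 6 Transfer of classical results

In this section we reason about type theory from the outside, in ordinary classical mathematics. The word *provably* refers to derivability in type theory.

### General statements

Call a statement about the groups $\pi_k(S^n)$, for $k\ge2$ and $n\ge1$, *arithmetical* if it is a first-order statement about natural numbers and elements of these groups, using the group laws and integer multiples. It may quantify over $n$ and $k$.

**Corollary 6.1.** *Every arithmetical theorem of ZFC about the homotopy groups of topological spheres holds for the groups $\pi_k(\mathbb S^n)$ in homotopy type theory with the axiom of choice.*

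*Proof.* Code words by natural numbers. By the theorems of Milnor and Moore, ZFC proves the statement equivalent to a sentence of first-order arithmetic about the right-hand side of theorem 1. Under the axiom of choice, the cumulative hierarchy is a model of ZFC [UF13, theorem 10.5.11], and its natural numbers are isomorphic to $\mathbb N$. So this sentence holds in $\mathbb N$. Theorem 1 translates it into the statement about the $\pi_k(\mathbb S^n)$. ∎

For example, the axiom of choice implies that $\pi_k(\mathbb S^2)$ is nontrivial for every $k\ge2$, by [IMW16]. It also implies that $p^n$ annihilates the $p$-primary torsion of $\pi_k(\mathbb S^{2n+1})$ for every prime $p\ge5$, by [CMN79].

### Individual values

We now return to type theory without choice. A simplicial set is *finite* if it has finitely many nondegenerate simplices. It is then described by a finite table and defines a closed term, and the same holds for maps. The assertion that a given finite diagram of finite simplicial sets commutes, is a pullback, or is a pushout along an inclusion reduces to a finite computation, because all dimensions are bounded. Such assertions are therefore provable when true.

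For classical spaces, an $\ell$-equivalence is a map inducing an equivalence of $\ell$-th Postnikov sections. An *$\ell$-model* of a pointed space $X$ is a finite pointed simplicial set whose $\ell$-th Postnikov section is pointed equivalent to that of $X$. A space has *finite type* if it is weakly equivalent to a simplicial set with finite skeleta.

**Proposition 6.2.**

1. *If a map $f:K\to L$ of finite simplicial sets is classically an $\ell$-equivalence, then $|f|$ is provably an $\ell$-equivalence.*
2. *If $K$ and $L$ are $\ell$-models of the same space, then provably $\|\,|K|\,\|_\ell\simeq\|\,|L|\,\|_\ell$ as pointed types.*

*Proof.* Call $K\subset K'$ *elementary* if it is a finite composite of pushouts of horn inclusions and of inclusions $\partial\Delta^m\subset\Delta^m$ with $m\ge\ell+2$. Such a map is classically an $\ell$-equivalence. Its realization is provably one, by proposition 3.4 and because $\mathbb S^{m-1}$ is $(m-2)$-connected.

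The small object argument for these inclusions gives a Kan complex $K^\infty\supset K$ which is an $\ell$-th Postnikov section of $K$. Every finite simplicial subset of $K^\infty$ lies in an elementary extension of $K$.

(1) There are a map $g:L\to K^\infty$ and a simplicial homotopy from $gf$ to the inclusion. Both factor through an elementary extension $K'$. By corollary 4.3, $|g|\circ|f|$ is provably an $\ell$-equivalence. The map $g:L\to K'$ is again a classical $\ell$-equivalence of finite simplicial sets. So the same argument gives $g'$ such that $|g'|\circ|g|$ is provably an $\ell$-equivalence. The truncation of $|g|$ then has both a left and a right inverse, and the claim for $|f|$ follows.

(2) There is a pointed $\ell$-equivalence $L\to K^\infty$. It factors through an elementary extension of $K$, and we apply (1). ∎

**Proposition 6.3.** *Let $X'\to X\to Y$ be a fiber sequence of pointed spaces, with $Y$ connected and with $X'$ and $Y$ of finite type. For every $\ell\ge1$ there is a pointed map $p:E\to B$ of finite simplicial sets, with basepoint $b$ in $B$, such that*

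- *$E_b$, $E$ and $B$ are $\ell$-models of $X'$, $X$ and $Y$;*
- *the map $|E_b|\to\mathrm{fib}_{|p|}(b)$ is provably an $\ell$-equivalence.*

*Proof.* We may assume that $X\to Y$ is a fibration. Choose a finite simplicial complex with a vertex $b$ and a pointed $(\ell+1)$-equivalence to $Y$. Pull the fibration back to it. The total space of the pullback maps to $X$ by an $\ell$-equivalence.

Let $P$ be the poset of simplices of the complex, and $B$ the nerve of $P$. For $x\in P$, let $\widetilde J(x)$ be the singular complex of the part of the fibration over the closed simplex $x$. Then $\widetilde J$ is a functor from $P$ to Kan complexes equivalent to $X'$. It sends all arrows to weak equivalences, and its homotopy colimit is equivalent to the total space of the pullback.

We construct a functor $J$ from $P$ to finite simplicial sets, with a natural $\ell$-equivalence $J\to\widetilde J$, by induction along $P$. At $x$, the simplicial set $C:=\operatorname{colim}_{y<x}J(y)$ is finite and maps to $\widetilde J(x)$. If $x=b$, we add to $C$ a vertex mapping to the basepoint. Choose $m\ge\max(\ell,\dim C)$ and an $m$-equivalence $J_0\to\widetilde J(x)$ with $J_0$ finite. Factor it as a sequence of horn attachments followed by a Kan fibration. This fibration has the lifting property for $\partial\Delta^i\subset\Delta^i$ when $i\le m$, so the map from $C$ lifts. The lift lands in an extension of $J_0$ by finitely many horn attachments, and we take this extension as $J(x)$.

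Let $E$ be the homotopy colimit of $J$. Its $r$-simplices are the pairs consisting of a chain $x_0\le\dots\le x_r$ and an $r$-simplex of $J(x_0)$. It is finite, it maps to $B$, and $E_b=J(b)$. Homotopy colimits preserve $\ell$-equivalences, which gives the first claim.

For $\sigma=(x_0\le\dots\le x_r)$, the simplicial set $E_\sigma$ is the homotopy colimit of $J(x_0)\to\dots\to J(x_r)$, so its canonical map to $J(x_r)$ is a weak equivalence. On the fiber over the $i$-th vertex, this map is the $\ell$-equivalence $J(x_i)\to J(x_r)$. Hence each $E_{\sigma v}\to E_\sigma$ is a classical $\ell$-equivalence. There are finitely many pairs $(\sigma,v)$ with $r\le\dim B$. We apply proposition 6.2(1) to each of them and conclude by proposition 4.2. ∎

Recall that a connected space is *simple* if its fundamental group is abelian and acts trivially on the higher homotopy groups. A simple space with finitely generated homotopy groups has finite type [MP12, theorem 4.5.2].

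**Proposition 6.4.** *Let $X$ be a simple pointed space with finitely generated homotopy groups, let $k\ge1$, and write $\pi_k(X)$ as a finite product $A$ of cyclic groups. For every $k$-model $K$ of $X$, provably $\pi_k|K|\simeq A$.*

*Proof.* By proposition 6.2(2) it is enough to treat one $k$-model. We use induction on $k$.

Let $k=1$. By proposition 3.5, the group $\pi_1|K|$ provably has the finite presentation given by a spanning tree of $K$. An isomorphism between two finitely presented groups is witnessed by finite data: the images of the generators in both directions, and finitely many derivations of equations from the relations. The classical isomorphism with $A$ is therefore provable.

Let $k\ge2$ and put $\ell:=k+1$. We use a second induction, on the rank of $\pi_1(X)$.

Suppose that the rank is $0$. Then $\Omega X$ has finitely many components, each simple with finitely generated homotopy groups, so it has finite type. Apply proposition 6.3 to $\Omega X\to *\to X$. By proposition 6.2(2), the type $|E|$ is provably $\ell$-connected. The long exact sequence then provably gives
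$$\pi_k|B|\simeq\pi_{k-1}(\mathrm{fib}_{|p|}(b))\simeq\pi_{k-1}|E_b|.$$
Since realization preserves sums, we may replace $E_b$ by the component of its basepoint. This is a $(k-1)$-model of the base component of $\Omega X$, and the induction hypothesis on $k$ applies.

Suppose that the rank is positive. Choose a map $X\to S^1$ which is surjective on $\pi_1$. Its homotopy fiber $X'$ is a connected covering of $X$. It is simple, its fundamental group has smaller rank, and its higher homotopy groups are those of $X$. Apply proposition 6.3 to $X'\to X\to S^1$. Provably $\|\,|B|\,\|_\ell\simeq\|\mathbb S^1\|_\ell$, so $\pi_k|B|$ and $\pi_{k+1}|B|$ are trivial. The long exact sequence provably gives $\pi_k|E|\simeq\pi_k|E_b|$, and the induction hypothesis on the rank applies. ∎

*Proof of theorem 2.* The topological sphere $S^n$ is simple, and its homotopy groups are finitely generated by Serre's theorem [Ser51]. We apply proposition 6.4 to its model $S^n_\bullet$ and use $|S^n_\bullet|\simeq\mathbb S^n$. ∎

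**Corollary 6.5.** *Every correct table of homotopy groups of spheres is provable in homotopy type theory. In particular, it is provable that*
$$\pi_5(\mathbb S^3)\simeq\mathbb Z/2\mathbb Z,\qquad\pi_6(\mathbb S^3)\simeq\mathbb Z/12\mathbb Z,\qquad\pi_7(\mathbb S^4)\simeq\mathbb Z\times\mathbb Z/12\mathbb Z,$$
*that $\pi_{n+3}(\mathbb S^n)\simeq\mathbb Z/24\mathbb Z$ for all $n\ge5$, and that $\pi_{n+7}(\mathbb S^n)\simeq\mathbb Z/240\mathbb Z$ for all $n\ge9$.*

*Proof.* We apply theorem 2 to the classical values [Tod62]. For the last two statements, the Freudenthal suspension theorem in type theory [Bru16, chapter 3] reduces $\pi_{n+j}(\mathbb S^n)$ with $n\ge j+2$ to the single case $n=j+2$. ∎

## Conclusion

Univalence and higher inductive types suffice to identify all homotopy groups of spheres with their combinatorial counterparts, by a single constructive proof.

**Comparison with classical proofs.** Classically, geometric realization comes first and the Kan–Thurston theorem is a later result about it. Here the order is reversed. The infinite amount of gluing data is handled in the ordinary category of groupoids, and higher types appear only when the acyclic simplices are collapsed. This realizes simplicial objects in sets. It does not give a definition of semisimplicial types.

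**Future work.** The proofs above have not been checked in a proof assistant. Theorem 2 takes the classical values as input, so short synthetic computations such as that of [Bru16] remain of independent interest. It would also be useful to know for which statements the axiom of choice can be removed from corollary 6.1. By theorem 1, this is now a question about free groups.
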